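\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\Lc}{{\mathcal L}}
\newcommand{\Ac}{{\mathcal A}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Pc}{{\mathcal P}}
\newcommand{\Uc}{{\mathcal U}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\cl}{\mathrm{cl}}

\begin{document}

\title[Optimal Dowling--Wilson inequalities]{Curvature criteria on geometric lattices\\ and the optimal Dowling--Wilson inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W_k$ be the number of flats of rank $k$ in a matroid of rank $r$. The Dowling--Wilson conjecture, proved by Braden, Huh, Matherne, Proudfoot and Wang, states that $W_j\geq W_k$ for $k\leq j\leq r-k$. We determine the optimal constant in each of these inequalities. For every matroid,
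\[W_j\Big/\binom rj\;\geq\; W_k\Big/\binom rk,\qquad k\leq j\leq r-k,\]
and for $k<j<r-k$ the Boolean lattice is the only case of equality. The same bound holds for the upper shadow of any family of flats. The proof adapts to lattices of flats the local criteria for entropic curvature of Rapaport and Samson, and combines them with the top-heavy theorem.

The method also shows that the strongest log-concavity conjecture of Mason for the numbers $W_k$, which is false in general, holds for every geometric lattice with the normalized matching property.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction and outline of the paper}

This section describes the problem, explains how curvature enters, and gives the plan of the paper. It ends with the main theorem.

Let $M$ be a simple matroid of rank $r$ on a set $E$ of $n$ points. Let $\Lc_k$ be the set of its flats of rank $k$, and let $W_k:=|\Lc_k|$ be the $k$-th {\it Whitney number of the second kind}. The comparison of these numbers goes back to the inequality $W_2\geq W_1$ of de Bruijn and Erd\H os \cite{dBE48}, valid for $r\geq3$, and to its extension $W_{r-1}\geq W_1$ \cite{BK68,Gre70}. Dowling and Wilson \cite{DW74,DW75} conjectured that
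\begin{equation}\label{DW}
W_j\geq W_k\qquad\mbox{for all }k\leq j\leq r-k .
\end{equation}
This was proved by Huh and Wang \cite{HW17} for representable matroids and by Braden, Huh, Matherne, Proudfoot and Wang \cite{BHMPW} in general.

The constant $1$ in \eqref{DW} is optimal for $j=r-k$. Between the ranks $k$ and $r-k$ one expects real growth, and \eqref{DW} gives none. The problem solved in this paper is to determine, for all $0\leq k<j\leq r$, the constant
\[c(r,k,j):=\inf\big\{W_j(M)/W_k(M)\;\big|\; M\mbox{ has rank }r\big\}.\]
For $k\leq1$ the answer follows from the theorem of \cite{DW74} on the slimmest geometric lattices,
\begin{equation}\label{slim}
W_j\geq\binom{r-2}{j-1}(n-r)+\binom rj,\qquad 0<j<r .
\end{equation}
For $k\geq 2$ and $j<r-k$ we know of no earlier determination of $c(r,k,j)$, nor of a published conjecture for its value.

Log-concavity cannot be used to fill this gap. Mason \cite{Mas72} conjectured that
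\begin{equation}\label{Mason}
W_k^2\geq \frac{k+1}{k}\cdot\frac{n-k+1}{n-k}\;W_{k-1}W_{k+1},\qquad 0<k<r.
\end{equation}
The case $k=2$ was proved by Seymour \cite{Sey82} when lines have at most four points, and the points-lines-planes conjecture was recently settled for all matroids by Dong, Liu and Mao \cite{DLM26}. For general $k$, however, the sequence $(W_k)$ need not be log-concave \cite{Lar26}, or even unimodal \cite{DLLW26}.

Our substitute for log-concavity comes from discrete curvature. Rapaport and Samson \cite{RS23} showed that the convexity of entropy along the Schr\"odinger bridges at zero temperature of \cite{Sam22} can be checked on balls of radius two. For the counting measure on a graph, their criterion involves the constant
\begin{equation}\label{defK0}
K_0(z,W):=\sup_\alpha\sum_{z''\in W}\big|]z,z''[\big|\Big(\prod_{z'\in]z,z''[}\alpha(z')\Big)^{2/|]z,z''[|}.
\end{equation}
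Here $W$ is a set of vertices at distance two from $z$, $]z,z''[$ is the set of common neighbours of $z$ and $z''$, and $\alpha$ runs over the probability vectors on the neighbours of $z$. A uniform bound $K_0<1$ gives positive curvature. The mechanism is that a Schr\"odinger coupling has a product form. It therefore cannot favour one midpoint of two given vertices over another, and a global comparison of three consecutive measures reduces to a finite optimization problem.

We apply this mechanism to the lattice of flats, along increasing paths only. Section \ref{sectframework} introduces the families of flats of least expansion and the Schr\"odinger couplings that they carry. In Section \ref{sectlocal} we bound the constant \eqref{defK0} below a flat, and we give the sharper local criterion that the optimal constant requires (Theorem \ref{thmlocal}). Section \ref{sectglobal} turns this criterion into a comparison of consecutive expansion rates (Theorem \ref{thmtwostep}). Applications to antichains and to Mason's conjecture are in Section \ref{sectappl}, and Section \ref{sectcomp} discusses related approaches. The proofs are collected in Appendices A and B.

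For a family $\Ac\subset\Lc_k$, let $\nabla^i\Ac$ be the set of flats of rank $k+i$ that contain a member of $\Ac$, and let $\nabla\Ac:=\nabla^1\Ac$. The matroid $M$ is {\it free} if $n=r$, that is, if its lattice of flats is Boolean.

\begin{theorem}\label{thmmain}
Let $M$ be a simple matroid of rank $r$ and let $0\leq k\leq j\leq r-k$. Every family $\Ac\subset\Lc_k$ satisfies
\begin{equation}\label{main}
\frac{|\nabla^{j-k}\Ac|}{\binom rj}\geq\frac{|\Ac|}{\binom rk}.\qquad\mbox{In particular,}\qquad \frac{W_j}{\binom rj}\geq\frac{W_k}{\binom rk}.
\end{equation}
If $k<j<r-k$ and equality holds for some non-empty family, then $M$ is free. Consequently, for all $0\leq k<j\leq r$,
\[c(r,k,j)=\binom rj\Big/\binom rk\quad\mbox{if }j+k\leq r,\qquad\qquad c(r,k,j)=0\quad\mbox{if }j+k>r.\]
\end{theorem}

The central case is $j=k+1$. It says that the local LYM inequality of the Boolean lattice,
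\begin{equation}\label{onestep}
|\nabla\Ac|\geq\frac{r-k}{k+1}\,|\Ac|,\qquad \Ac\subset\Lc_k,\quad k<r/2,
\end{equation}
holds in the lower half of every geometric lattice. This is not a matter of comparing degrees. A flat of rank $k$ has at least $r-k$ covers, but a flat of rank $k+1$ may contain arbitrarily many flats of rank $k$, and \eqref{onestep} fails for projective geometries over large fields as soon as $k\geq r/2$.

\section{Framework of the paper - Schr\"odinger couplings between consecutive ranks}\label{sectframework}

All matroids are finite and simple, which is no restriction when counting flats. We refer to \cite{Oxl11} for the basic theory. A flat $H$ {\it covers} a flat $F$ if $F\subset H$ and $\rk H=\rk F+1$. Two standard facts are used throughout.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} If two distinct flats $H,H'$ cover $F$, then $H\cap H'=F$, and exactly one flat of rank $\rk F+2$ contains both.
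\item\label{F2} As $H$ runs over the covers of $F$, the sets $H\setminus F$ partition $E\setminus F$. In particular a flat of rank $k$ has at most $n-k$ covers.
\end{enumerate}

The only deep result that we use is the top-heavy theorem, in the following form.

\begin{theorem}\label{thmBHMPW}\cite[Theorem 1.1]{BHMPW}
For $k\leq r/2$ there is an injection $\iota:\Lc_k\to\Lc_{r-k}$ such that $F\subset\iota(F)$ for all $F$. Hence $|\nabla^{r-2k}\Ac|\geq|\Ac|$ for every $\Ac\subset\Lc_k$.
\end{theorem}

\begin{definition}
For $0\leq k<r$, the expansion rate at rank $k$ is
\[\rho_k:=\min_{\emptyset\neq\Ac\subset\Lc_k}\frac{|\nabla\Ac|}{|\Ac|}.\]
A non-empty family that achieves the minimum is called tight. It is minimal tight if no proper subfamily is tight.
\end{definition}

Working with a family of least expansion is an idea from the method of Pl\"unnecke \cite{Plu70}, see also Petridis \cite{Pet12}.

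Let $\theta:\Lc_k\to[0,\infty)$ be a non-zero function. For $H\in\Lc_{k+1}$ and $F\in\Lc_k$ with $F\subset H$, set
\begin{equation}\label{defw}
\beta_H:=\sum_{F'\subset H}\theta_{F'},\qquad w(F,H):=\frac{\theta_F}{\beta_H},\qquad s_H:=\sum_{F'\subset H}w(F',H)^2,\qquad a_F:=\sum_{H'\supset F}w(F,H').
\end{equation}
We put $w(F,H)=0$ when $\theta_F=0$, and sums over $H$ are restricted to $\beta_H>0$. Each such $H$ spreads a unit mass over the flats that it covers. The number $a_F$ is the mass received by $F$. The number $s_H\in(0,1]$ is the probability that two independent samples from $w(\cdot,H)$ coincide.

The kernel $w$ is a function of $F$ times a function of $H$, which is the form of a Schr\"odinger coupling. The next lemma, a version of matrix scaling \cite{SK67}, says that such kernels couple the uniform measures on a tight family and on its shadow, up to an arbitrarily small error.

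\begin{lemma}\label{lemscaling}
Let $\Ac\subset\Lc_k$ be tight and let $\varepsilon>0$. There is a function $\theta$, positive on $\Ac$ and zero elsewhere, such that $|a_F-\rho_k|\leq\varepsilon$ for all $F\in\Ac$. If $\Ac$ is minimal tight, one may take $\varepsilon=0$.
\end{lemma}

\section{Local criteria for any matroid}\label{sectlocal}

In this section $N$ is a simple matroid of rank $m\geq2$. Later it will be the restriction of $M$ to a flat of rank $k+2$. The letter $H$ denotes a hyperplane of $N$, and $F$ denotes a {\it coline}, that is, a flat of rank $m-2$. The {\it pencil} $\Pc_F$ is the set of hyperplanes that contain $F$, and $d_F:=|\Pc_F|\geq2$. We write
\[\lambda:=\frac m{m-1}.\]
In the Hasse diagram of $N$, the common neighbours of the top element and of $F$ are the members of $\Pc_F$.

\begin{proposition}\label{propK0}
If $z$ is the top element of the lattice of flats of $N$ and $W$ is the set of colines, then $K_0(z,W)\leq1-1/m$. Equality holds when $N$ is free.
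\end{proposition}

Thus the downward direction is positively curved, by an amount that depends only on the rank. This is enough for Mason-type inequalities, but it loses a constant factor in Theorem \ref{thmmain}. We need a criterion that also takes account of the collision probabilities $s_H$.

Let $\theta$ be a non-zero, non-negative function on the colines of $N$. With the notation \eqref{defw}, put
\begin{equation}\label{defPhi}
\Phi_H:=\sum_{F\subset H}\;\sum_{H'\in\Pc_F\setminus\{H\}}w(F,H)\,w(F,H').
\end{equation}

\begin{theorem}\label{thmlocal}
For every simple matroid $N$ of rank $m\geq2$ and every such $\theta$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item One has $\sum_H\Phi_H\geq\lambda$.
\item For every $\rho\geq\lambda$,
\begin{equation}\label{local}
\sum_H\frac{\Phi_H}{\rho-s_H}\geq\frac m{(m-1)\rho-1}.
\end{equation}
\item If equality holds in \eqref{local}, then $N$ is free and $\theta_F>0$ for every coline $F$.
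\end{enumerate}
\end{theorem}

{\bf Comments:}
\begin{enumerate}[label=(\roman*)]
\item If $N$ is free and $\theta$ is constant, then $\Phi_H=s_H=1/(m-1)$, and both inequalities are equalities.
\item A hyperplane of a free matroid contains $m-1$ colines, so that $s_H\geq1/(m-1)$. In that case \eqref{local} follows at once from item (i). In general $s_H$ can be arbitrarily small. The content of \eqref{local} is that a matroid with small collision probabilities has enough additional curvature to compensate.
\item Some lower bound on $\rho$ is necessary. Let $N$ be the direct sum of two lines with $t$ points each, and let $\theta$ be the indicator of the colines that meet both lines. The left-hand side of \eqref{local} equals $2/(\rho-1/t)$. For large $t$ this is less than $4/(3\rho-1)$ whenever $1/3<\rho<1$.
\end{enumerate}

\section{From the local criteria to expansion rates}\label{sectglobal}

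We return to the matroid $M$. Summing Theorem \ref{thmlocal} over the flats of rank $k+2$ gives the following result, which does not use Theorem \ref{thmBHMPW}.

\begin{theorem}\label{thmtwostep}
Let $0\leq k\leq r-2$ and let $\Ac\subset\Lc_k$ be tight.
\begin{enumerate}[label=(\roman*)]
\item One has
\[|\nabla^2\Ac|\leq\frac{k+1}{k+2}\cdot\frac{n-k-1}{n-k}\;\rho_k\,|\nabla\Ac|.\]
\item For every $\rho\geq\max\big(\rho_k,\frac{k+2}{k+1}\big)$,
\begin{equation}\label{twostep}
|\nabla^2\Ac|\leq\frac{(k+1)\rho-1}{k+2}\;|\nabla\Ac|.
\end{equation}
\item Suppose that $\Ac$ is minimal tight, that $\rho_k\geq\frac{k+2}{k+1}$, and that equality holds in \eqref{twostep} for $\rho=\rho_k$. Then $\rho_k=\frac{n-k}{k+1}$.
\end{enumerate}
\end{theorem}

{\bf Comments:}
\begin{enumerate}[label=(\roman*)]
\item Since $\rho_{k+1}\leq|\nabla^2\Ac|/|\nabla\Ac|$, item (i) shows that $\frac{k+1}{n-k}\,\rho_k$ is non-increasing in $k$. In other words, \eqref{Mason} becomes true for all matroids when each ratio $W_{k+1}/W_k$ is replaced by $\rho_k$.
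\item Put $R_k:=(k+1)\rho_k$, which equals $r-k$ for the free matroid. Item (ii) gives
\begin{equation}\label{recursion}
R_{k+1}\leq\max\big(R_k-1,\;k+1\big).
\end{equation}
So $R_k$ drops by at least one at each step as long as $R_k\geq k+2$. If it were below the Boolean value at some rank in the lower half, it would contradict Theorem \ref{thmBHMPW} at the middle. This is how Theorem \ref{thmmain} is proved.
\item Item (i) alone does not give this drop. For odd $r$, the monotonicity of $R_k$ yields only $R_k\geq(r+1)/2$ in the lower half, which is about half of the optimal bound when $k$ is small.
\end{enumerate}

\section{Applications}\label{sectappl}

\subsection{Antichains}
Geometric lattices do not satisfy the LYM inequality in general. In the lower half they satisfy its version with Boolean weights.

\begin{corollary}\label{corLYM}
Let $j\leq\lceil r/2\rceil$ and let $\Cc$ be an antichain of flats of rank at most $j$. Then
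\[\sum_{F\in\Cc}\binom r{\rk F}^{-1}\leq W_j\binom rj^{-1}.\]
\end{corollary}

Equality holds for $\Cc=\Lc_j$, in every matroid.

\subsection{Mason's conjecture under normalized matching}
The ranks $k-1$ and $k$ have the {\it normalized matching property} if $|\nabla\Ac|/W_k\geq|\Ac|/W_{k-1}$ for all $\Ac\subset\Lc_{k-1}$. A lattice has this property if all pairs of consecutive ranks have it.

\begin{corollary}\label{corMason}
Let $0<k<r$. If the ranks $k-1$ and $k$ have the normalized matching property, then Mason's inequality \eqref{Mason} holds at $k$.
\end{corollary}

{\bf Comments:}
\begin{enumerate}[label=(\roman*)]
\item Nothing is assumed about the flats of rank $k+1$. Every counterexample to \eqref{Mason}, including those of \cite{Lar26,DLLW26}, must violate normalized matching just below the rank at which it fails.
\item Harper \cite{Har74} and Hsieh and Kleitman \cite{HK73} proved that the product of two graded posets with the normalized matching property has this property, provided that both have log-concave rank numbers. By Corollary \ref{corMason} the proviso is automatic for geometric lattices. Hence a direct product of geometric lattices with the normalized matching property has this property.
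\end{enumerate}

\section{Comparisons with other approaches}\label{sectcomp}

{\it Hodge theory.} The proofs of \eqref{DW} in \cite{HW17,BHMPW} rest on the injectivity of a Lefschetz operator, which gives the constant $1$. We do not reprove that theorem. Our proof of \eqref{onestep} uses it only across the middle of the lattice, and obtains the rest from curvature. For the Betti numbers of the intersection cohomology of a matroid, the analogue of the second inequality in \eqref{main} follows from the $\gamma$-positivity proved in \cite{FMSV24}. Those numbers are symmetric about $r/2$ and in general larger than the $W_k$, so this does not compare numbers of flats.

{\it Entropic curvature.} The theorem of \cite{RS23} does not give positive curvature for the Hasse diagram as a graph. Two flats of equal rank may have a single common neighbour, and the unrestricted constant \eqref{defK0} is then at least $1$. What we take from \cite{RS23} is the reduction to an optimization over intervals of length two by means of product-form couplings. When all pencils have two members, \eqref{defK0} is the quadratic program of Motzkin and Straus \cite{MS65}, as observed in \cite{RS23}. In our setting a basis of the matroid takes the place of the clique number.

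{\it What is not proved.} For $k=1$, the bound \eqref{slim} is sharper than \eqref{main} when $n>r$ and $1<j<r-1$. We have no such refinement for general $k$. Corollary \ref{corMason} is conditional, unlike the result of \cite{DLM26} for $k=2$, and it does not decide whether $W_3^2\geq W_2W_4$ holds for all matroids.

\section{Appendix A}

\begin{proof}[Proof of Lemma \ref{lemscaling}]
For $t\in\R^\Ac$ let
\[\Psi(t):=\sum_{H\in\nabla\Ac}\log\Big(\sum_{F\in\Ac,\,F\subset H}e^{t_F}\Big)-\rho_k\sum_{F\in\Ac}t_F .\]
With $\theta_F=e^{t_F}$ on $\Ac$, one has $\partial\Psi/\partial t_F=a_F-\rho_k$. Since $|\nabla\Ac|=\rho_k|\Ac|$, the function $\Psi$ is unchanged when a constant is added to $t$. Assume that $\min t=0$, and put $\Ac_y:=\{F\in\Ac\,|\,t_F>y\}$. Bounding each inner sum below by its largest term gives
\[\Psi(t)\geq\int_0^{\max t}\big(|\nabla\Ac_y|-\rho_k|\Ac_y|\big)\,dy\geq0 .\]
So $\Psi$ is bounded below, and $\Psi(t)+\varepsilon\sqrt{1+|t|^2}$ attains its minimum. At a minimizer the gradient of $\Psi$ has norm at most $\varepsilon$.

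Now let $\Ac$ be minimal tight. For $0\leq y<\max t$, the family $\Ac_y$ is a non-empty proper subfamily of $\Ac$. The integrand is therefore at least a positive constant independent of $t$. Hence $\Psi$ is coercive modulo constants, and it has a critical point.
\end{proof}

For positive numbers $y_1,\ldots,y_d$ with $d\geq2$, set
\[\kappa(y_1,\ldots,y_d):=\sum_{i=1}^d y_i\Big(\sum_{l\neq i}\frac1{y_l}\Big)^{-1}.\]
The inequality between the harmonic and arithmetic means gives
\begin{equation}\label{HMAM}
\Big(\sum_{l\neq i}\frac1{y_l}\Big)^{-1}\leq\frac1{(d-1)^2}\sum_{l\neq i}y_l .
\end{equation}
We also need a bound that singles out two of the variables.

\begin{lemma}\label{lempencil}
For $t\geq0$ and positive numbers $p,q,\gamma_1,\ldots,\gamma_t$,
\[\kappa(p,q,\gamma_1,\ldots,\gamma_t)\leq2pq+\frac12\sum_{i=1}^t\gamma_i^2 .\]
\end{lemma}

\begin{proof}
Let $g:=\sqrt{pq}$, so that $1/p+1/q\geq2/g$. By symmetry we may assume that $q\geq g$. The terms of $\kappa$ that belong to $p$ and to $q$ are each at most $pq$. If $\gamma_i\geq g$, the term that belongs to $\gamma_i$ is at most $\gamma_ig/2\leq\gamma_i^2/2$. This proves the lemma unless the number $\nu$ of indices with $\gamma_i<g$ is positive.

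For such an index, the reciprocals of the other variables sum to at least $(\nu+1)/g$. Its term is therefore at most
\[\frac{\gamma_i\,g}{\nu+1}\leq\frac{\gamma_i^2}2+\frac{g^2}{2(\nu+1)^2}.\]
The total excess is at most $\nu g^2/(2(\nu+1)^2)\leq pq/8$. On the other hand some $\gamma_i$ is less than $q$, so the term that belongs to $p$ is at most $pq/2$. This saving covers the excess.
\end{proof}

In the rest of this appendix $N$ is a simple matroid of rank $m\geq2$, with a fixed basis $B$. For a hyperplane $H$, let $T_H:=B\setminus H$, which is non-empty. Let $u_H\in\R^B$ be the uniform probability vector on $T_H$. For $e\in B$, the only hyperplane with $T_H=\{e\}$ is $H_e:=\cl(B\setminus\{e\})$. For distinct $e,f\in B$, the coline $F_{ef}:=\cl(B\setminus\{e,f\})$ is called {\it basic}. Its pencil consists of the hyperplanes with $T_H\subset\{e,f\}$.

\begin{lemma}\label{lemtraces}
Let $H\neq H'$ be hyperplanes. Then $\langle u_H,u_{H'}\rangle\leq1/2$. If both belong to a pencil $\Pc_F$, then
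\begin{equation}\label{trace1}
\frac1{d_F-1}\leq1-\langle u_H,u_{H'}\rangle .
\end{equation}
If moreover $F$ is not basic, then
\begin{equation}\label{trace2}
\frac1{(d_F-1)^2}\leq1-2\langle u_H,u_{H'}\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Write $T=T_H$ and $T'=T_{H'}$. Then
\[\langle u_H,u_{H'}\rangle=\frac{|T\cap T'|}{|T|\,|T'|}\leq\frac1{\max(|T|,|T'|)} .\]
If $T$ and $T'$ are both singletons, they are distinct and the product vanishes. This proves the first claim, and \eqref{trace1} follows when $d_F\geq3$. If $d_F=2$, then $H\cup H'$ is the whole ground set by \ref{F2}. Hence $T\cap T'=\emptyset$, and \eqref{trace1} and \eqref{trace2} both hold.

Finally let $d_F\geq3$, with $F$ not basic. Then $|T\cup T'|\geq3$. Indeed, otherwise $H$ and $H'$ would both contain a basic coline, which would equal $F$ by \ref{F1}. If one of $T,T'$ has at least three elements, the product is at most $1/3$. If not, it is $0$ or $1/4$. In all cases the right-hand side of \eqref{trace2} is at least $1/3$, while the left-hand side is at most $1/4$.
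\end{proof}

Let $\theta$ be as in Theorem \ref{thmlocal}. The kernel $w$ is invariant under scaling of $\theta$, so we may assume that $\sum_H\beta_H=1$. Call a coline {\it active} if $\theta_F>0$. Every member of the pencil of an active coline has $\beta_H>0$. For $F$ active and $H\in\Pc_F$, put
\[h(F,H):=\Big(\sum_{H'\in\Pc_F\setminus\{H\}}\frac1{\beta_{H'}}\Big)^{-1},\qquad b_H:=\sum_{F\subset H,\;F\text{ active}}h(F,H).\]
The two quantities to be estimated are
\begin{equation}\label{defKS}
K:=\sum_H\beta_Hb_H=\sum_{F\text{ active}}\kappa\big((\beta_H)_{H\in\Pc_F}\big),\qquad\qquad S:=\sum_H\beta_Hs_H .
\end{equation}
The first is a harmonic-mean version of the sum in \eqref{defK0}. We express our bounds through
\[z:=\sum_H\beta_Hu_H,\qquad x_e:=\sum_{H:\,|T_H|\leq2}\beta_H^2\,u_H(e)^2,\qquad \ell(y):=\lambda+\lambda^2\Big(y-\frac1m\Big).\]
Thus $z$ is a probability vector on $B$. The function $\ell$ is the tangent at $y=1/m$ to the convex function $1/(1-y)$, and it is non-negative for $y\geq0$. Note that $0\leq x_e\leq z_e^2$, and that
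\begin{equation}\label{sumx}
\sum_{e\in B}x_e=\sum_{|T_H|=1}\beta_H^2+\frac12\sum_{|T_H|=2}\beta_H^2 .
\end{equation}

\begin{lemma}\label{lemKS}
With this notation,
\begin{align}
K&\leq1-2|z|^2+\sum_{e\in B}x_e,\label{boundK}\\
S&\geq\sum_{e\in B}\ell(z_e)\sum_H\beta_H^2\,u_H(e)\;\geq\;\sum_{e\in B}\ell(z_e)\,x_e.\label{boundS}
\end{align}
\end{lemma}

\begin{proof}
Put $c(H,H'):=1-2\langle u_H,u_{H'}\rangle$, so that $1-2|z|^2=\sum_{H,H'}c(H,H')\beta_H\beta_{H'}$. The diagonal coefficient $c(H,H)=1-2/|T_H|$ equals $-1$ if $|T_H|=1$, and it is non-negative otherwise. By \eqref{sumx}, the right-hand side of \eqref{boundK} is therefore at least
\begin{equation}\label{budget}
\sum_{H\neq H'}c(H,H')\,\beta_H\beta_{H'}+\frac12\sum_{|T_H|=2}\beta_H^2 ,
\end{equation}
where the first sum is over ordered pairs. All the terms of \eqref{budget} are non-negative, by Lemma \ref{lemtraces}.

We charge each active coline in \eqref{defKS} to some of these terms. If $F$ is not basic, then \eqref{HMAM} and \eqref{trace2} bound its contribution by
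\[\sum_{H,H'\in\Pc_F,\;H\neq H'}c(H,H')\,\beta_H\beta_{H'}.\]
If $F=F_{ef}$, then Lemma \ref{lempencil} bounds its contribution by
\[2\beta_{H_e}\beta_{H_f}+\frac12\sum_{T_H=\{e,f\}}\beta_H^2 ,\]
and $c(H_e,H_f)=1$. Two distinct hyperplanes lie in at most one common pencil, so no term of \eqref{budget} is used twice. This proves \eqref{boundK}.

For \eqref{boundS}, observe that $\sum_{H\in\Pc_F}1/h(F,H)=(d_F-1)\sum_{H\in\Pc_F}1/\beta_H$. With all sums over $F$ restricted to active colines, this gives
\[S=\sum_F\theta_F^2\sum_{H\in\Pc_F}\frac1{\beta_H}=\sum_H\sum_{F\subset H}\frac{\theta_F^2}{(d_F-1)h(F,H)}\geq\sum_H\frac{\beta_H^2}{\sum_{F\subset H}(d_F-1)h(F,H)},\]
by the Cauchy--Schwarz inequality. For $\beta_H>0$, the inequalities \eqref{HMAM} and \eqref{trace1} show that
\[0<\sum_{F\subset H}(d_F-1)h(F,H)\leq\sum_{F\subset H}\;\sum_{H'\in\Pc_F\setminus\{H\}}\big(1-\langle u_H,u_{H'}\rangle\big)\beta_{H'}\leq1-\langle u_H,z\rangle .\]
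Hence $S\geq\sum_H\beta_H^2\,\ell(\langle u_H,z\rangle)$. Since $\ell$ is affine and $u_H$ is a probability vector, this is the first inequality in \eqref{boundS}. The second follows from $\ell(z_e)\geq0$ and $u_H(e)\geq u_H(e)^2$.
\end{proof}

\section{Appendix B}

\subsection{Proofs of Proposition \ref{propK0} and Theorem \ref{thmlocal}}

\begin{proof}[Proof of Proposition \ref{propK0}]
Let $\alpha$ be a probability vector on the hyperplanes. Apply the arithmetic-geometric mean inequality to the ordered pairs in each pencil, and then use \eqref{trace1}. This gives
\begin{align*}
\sum_Fd_F\prod_{H\in\Pc_F}\alpha_H^{2/d_F}&\leq\sum_F\frac1{d_F-1}\sum_{H,H'\in\Pc_F,\;H\neq H'}\alpha_H\alpha_{H'}\\
&\leq\sum_{H,H'}\big(1-\langle u_H,u_{H'}\rangle\big)\alpha_H\alpha_{H'}=1-\Big|\sum_H\alpha_Hu_H\Big|^2\leq1-\frac1m .
\end{align*}
For the free matroid, the uniform vector gives equality.
\end{proof}

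\begin{proof}[Proof of Theorem \ref{thmlocal}]
We keep the notation of Appendix A. By the Cauchy--Schwarz inequality,
\[\Phi_H=\frac1{\beta_H}\sum_{F\subset H,\;F\text{ active}}\frac{\theta_F^2}{h(F,H)}\geq\frac{\beta_H}{b_H}.\]
The functions $1/y$ and $1/(yy')$ are convex for positive arguments, and $s_H\leq1<\rho$. Jensen's inequality for the probability vector $\beta$ therefore gives
\begin{equation}\label{Jensen}
\sum_H\Phi_H\geq\frac1K,\qquad\qquad\sum_H\frac{\Phi_H}{\rho-s_H}\geq\frac1{K(\rho-S)}.
\end{equation}

Put $\eta_e:=z_e-1/m$, so that $\sum_e\eta_e=0$. Define the non-negative numbers
\[V:=\lambda\sum_e\eta_e^2=\lambda\Big(|z|^2-\frac1m\Big),\qquad\qquad D:=\lambda\sum_e(z_e^2-x_e).\]
Since $\lambda(1-1/m)=1$, the bound \eqref{boundK} reads
\begin{equation}\label{KVD}
0<\lambda K\leq1-V-D .
\end{equation}
In particular $K\leq1/\lambda$, and item (i) follows from \eqref{Jensen}.

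We now estimate $S$. First, $\sum_e\eta_ez_e^2=\sum_e\eta_e^2(z_e+1/m)\geq0$, so that
\[\sum_e\ell(z_e)z_e^2\geq\lambda|z|^2\geq\frac\lambda m=\lambda-1 .\]
Next, for each $e$ the other $m-1$ coordinates of $\eta$ sum to $-\eta_e$. Hence $\sum_f\eta_f^2\geq\lambda\eta_e^2$, that is, $\lambda|\eta_e|\leq\sqrt V$. It follows that $\ell(z_e)\leq\lambda(1+\sqrt V)$. Writing $x_e=z_e^2-(z_e^2-x_e)$ in \eqref{boundS}, we obtain
\begin{equation}\label{SVD}
0<\lambda-S\leq1+D+D\sqrt V .
\end{equation}
Multiplying \eqref{KVD} and \eqref{SVD} gives
\begin{equation}\label{product}
\lambda K(\lambda-S)\leq(1-V-D)(1+D)+D\sqrt V\leq1-V-D^2+D\sqrt V\leq1-\frac{V+D^2}2 .
\end{equation}
For $\rho\geq\lambda$ we conclude that
\[K(\rho-S)=K(\lambda-S)+K(\rho-\lambda)\leq\frac1\lambda+\frac{\rho-\lambda}\lambda=\frac{(m-1)\rho-1}m .\]
Together with \eqref{Jensen}, this proves item (ii).

Assume that equality holds in \eqref{local}. Then $\lambda K(\lambda-S)=1$, and \eqref{product} forces $V=D=0$. So $z$ is uniform and $\sum_ex_e=1/m$. By \eqref{KVD} and \eqref{SVD} we must also have $K=1/\lambda$ and $S=\lambda/m$. The first inequality in \eqref{boundS} now gives $\sum_H\beta_H^2\leq1/m=\sum_ex_e$. In view of \eqref{sumx}, the vector $\beta$ is supported on the hyperplanes $H_e$, and $\beta_{H_e}=z_e=1/m$.

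Every active coline is then basic, has $d_F=2$, and contributes $2/m^2$ to $K$. Since $K=(m-1)/m$, all $\binom m2$ basic colines are active and have $d_F=2$. Suppose that $N$ has a point outside $B$. As $N$ is simple, the fundamental circuit of this point contains two distinct elements $e,f\in B$. The point then lies in neither $H_e$ nor $H_f$, which contradicts $d_{F_{ef}}=2$ by \ref{F2}. Thus $N$ is free. All its colines are basic, hence active.
\end{proof}

\subsection{Proofs of Theorem \ref{thmtwostep} and Theorem \ref{thmmain}}

\begin{proof}[Proof of Theorem \ref{thmtwostep}]
Let $\varepsilon>0$ and let $\theta$ be given by Lemma \ref{lemscaling}. The flats $H\in\Lc_{k+1}$ with $\beta_H>0$ are the members of $\nabla\Ac$.

For $G\in\nabla^2\Ac$, the restriction $N=M|G$ has rank $m=k+2$, and $\theta$ is not identically zero on its colines. The numbers $\beta_H$, $w(F,H)$ and $s_H$ depend only on the flats contained in $H$. They are therefore the same in $N$ as in $M$. Write $\Phi_{H,G}$ for the quantity \eqref{defPhi} computed in $N$. By \ref{F1}, for each $H\in\nabla\Ac$,
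\begin{equation}\label{identity}
\sum_{G\supset H}\Phi_{H,G}=\sum_{F\subset H}w(F,H)\big(a_F-w(F,H)\big).
\end{equation}

(i) Sum \eqref{identity} over $H$, and apply Theorem \ref{thmlocal} (i) to each $G$. Since a flat of rank $k$ has at most $n-k$ covers,
\[\frac{k+2}{k+1}\,|\nabla^2\Ac|\leq\sum_{F\in\Ac}\Big(a_F^2-\sum_{H\supset F}w(F,H)^2\Big)\leq\Big(1-\frac1{n-k}\Big)(\rho_k+\varepsilon)^2\,|\Ac| .\]
Let $\varepsilon\to0$ and use $\rho_k|\Ac|=|\nabla\Ac|$.

(ii) Put $\rho':=\rho+\varepsilon$. Then $a_F\leq\rho'$ for all $F$, so the right-hand side of \eqref{identity} is at most $\rho'-s_H$. Divide by this positive number, sum over $H$, and apply \eqref{local} to each $G$. This gives
\begin{equation}\label{sumlocal}
|\nabla\Ac|\geq\sum_{G\in\nabla^2\Ac}\;\sum_{H\subset G}\frac{\Phi_{H,G}}{\rho'-s_H}\geq\frac{k+2}{(k+1)\rho'-1}\,|\nabla^2\Ac| .
\end{equation}
Let $\varepsilon\to0$.

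(iii) Here we may take $\varepsilon=0$ and $\rho'=\rho_k$ in \eqref{sumlocal}. Equality then holds in \eqref{local} for every $G\in\nabla^2\Ac$. By Theorem \ref{thmlocal} (iii), each such $G$ is an independent set, all its subsets are flats, and all its subsets of size $k$ belong to $\Ac$.

Let $F\in\Ac$ and $e\in E\setminus F$. Some $G\in\nabla^2\Ac$ contains $F\cup\{e\}$. Hence $|F|=k$, the set $F\cup\{e\}$ is a flat, and all its subsets of size $k$ belong to $\Ac$. By successive exchanges, $\Ac$ consists of all subsets of $E$ of size $k$, and $\nabla\Ac$ of all subsets of size $k+1$. Therefore $\rho_k=\frac{n-k}{k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
We first prove \eqref{onestep}, which says that $R_k=(k+1)\rho_k\geq r-k$ for $k<r/2$. The proof is by downward induction on $k$.

If $r=2k+1$, then Theorem \ref{thmBHMPW} gives $\rho_k\geq1$, as required.

Let $r=2k+2$ and suppose that $\rho_k<\frac{k+2}{k+1}$. Apply \eqref{twostep} to a tight family $\Ac$, with $\rho=\frac{k+2}{k+1}$. This gives
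\[|\nabla^2\Ac|\leq\frac{k+1}{k+2}\,|\nabla\Ac|=\frac{k+1}{k+2}\,\rho_k\,|\Ac|<|\Ac|,\]
which contradicts Theorem \ref{thmBHMPW}. Hence $R_k\geq k+2=r-k$.

If $r\geq2k+3$, then $R_{k+1}\geq r-k-1>k+1$ by induction. The inequality \eqref{recursion} gives $R_k\geq R_{k+1}+1\geq r-k$. This completes the proof of \eqref{onestep}.

Now let $k\leq j\leq r-k$, and put $i:=\min(j,r-j)$, so that $k\leq i\leq r/2$. Iterating \eqref{onestep} gives
\[|\nabla^{i-k}\Ac|\geq|\Ac|\prod_{l=k}^{i-1}\frac{r-l}{l+1}=|\Ac|\binom ri\Big/\binom rk .\]
If $j\neq i$, then $j=r-i$, and Theorem \ref{thmBHMPW} applied to $\nabla^{i-k}\Ac$ gives $|\nabla^{j-k}\Ac|\geq|\nabla^{i-k}\Ac|$. Since $\binom ri=\binom rj$, this proves \eqref{main}.

Assume that $k<j<r-k$ and that equality holds for a non-empty family. Then $i>k$, so that $r\geq2k+2$, and the first step of the iteration is an equality. Thus $\rho_k=\frac{r-k}{k+1}\geq\frac{k+2}{k+1}$. Let $\Ac'$ be a minimal tight family. By \eqref{main} with $j=k+2$,
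\[|\nabla^2\Ac'|\geq\frac{(r-k)(r-k-1)}{(k+1)(k+2)}\,|\Ac'|=\frac{(k+1)\rho_k-1}{k+2}\,|\nabla\Ac'| .\]
So equality holds in \eqref{twostep} for $\rho=\rho_k$. Theorem \ref{thmtwostep} (iii) gives $\rho_k=\frac{n-k}{k+1}$, and hence $n=r$.

It remains to compute $c(r,k,j)$. If $j+k\leq r$, the free matroid attains the bound \eqref{main}. If $j+k>r$ and $k<j$, consider the projective geometry of rank $r$ over the field with $q$ elements. As $q\to\infty$, the ratio $W_j/W_k$ is equivalent to $q^{(j-k)(r-j-k)}$, which tends to $0$.
\end{proof}

\subsection{Proofs of Corollary \ref{corLYM} and Corollary \ref{corMason}}

\begin{proof}[Proof of Corollary \ref{corLYM}]
Let $\Cc_k:=\Cc\cap\Lc_k$, and let $\Uc_k$ be the set of flats of rank $k$ that contain a member of $\Cc$. Since $\Cc$ is an antichain, $\Uc_{k+1}$ is the disjoint union of $\nabla\Uc_k$ and $\Cc_{k+1}$. For $k<j$ we have $k<r/2$, so \eqref{onestep} gives
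\[\frac{|\Uc_{k+1}|}{\binom r{k+1}}\geq\frac{|\Uc_k|}{\binom rk}+\frac{|\Cc_{k+1}|}{\binom r{k+1}} .\]
Sum over $k<j$, and use $\Uc_0=\Cc_0$ and $|\Uc_j|\leq W_j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corMason}]
The hypothesis says that $\Lc_{k-1}$ is tight, with $\rho_{k-1}=W_k/W_{k-1}$. Theorem \ref{thmtwostep} (i), applied to this family, is the inequality \eqref{Mason}.
\end{proof}

\end{document}
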